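\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{assumption*}{Assumption}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\cC{{\mathcal C}}
\def\is{\equiv}
\DeclareMathOperator{\ord}{ord}

\title{Elliptic non-Wieferich primes using Frobenius lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be a rational point of infinite order on an elliptic curve $E$ and let $N_p$ be
the number of points of $E$ modulo $p$. Then $N_pP\is O\pmod p$, and $p$ is called a
Wieferich prime for $P$ if this congruence holds modulo $p^2$. In 1988 Silverman deduced
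from the $abc$-conjecture that there are infinitely many non-Wieferich primes when
$j(E)=0$ or $1728$.

We give unconditional examples for both invariants. For every rational point of infinite
order on $y^2=x^3+8$ or $y^2=x^3-2x$, a positive proportion of all primes is non-Wieferich.
\end{abstract}

\maketitle

\section{Introduction}
The model for our problem is Fermat's congruence $2^{p-1}\is1\pmod p$. An odd prime $p$ is
called a \emph{Wieferich prime} if the congruence holds modulo $p^2$. By Eisenstein's formula
\begin{equation}\label{eisenstein}
\frac{2^{p-1}-1}{p}\is-\frac12\sum_{0<j<p/2}\frac1j\pmod p
\end{equation}
this amounts to the vanishing of a finite sum modulo $p$. Only two such primes are known.
Nevertheless, the infinitude of the \emph{other} primes was established only very recently, by
Bachmann \cite{Ba}, who adapted a determinant method of Matsusaka \cite{Ma}. Ogarko \cite{Og}
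has since shown that more than one third of all primes are non-Wieferich, and Nishibuchi
\cite{Ni} obtained a positive proportion in the analogous problem for the Fibonacci numbers.

These results on Wieferich primes concern the multiplicative group. Now let $E$ be an elliptic
curve over $\Q$ and $P\in E(\Q)$ a point of infinite order. For a prime $p$ of good reduction put
$N_p=\#E(\F_p)$. We call $p$ a \emph{Wieferich prime for $P$} if
$$
N_pP\is O\pmod{p^2},
$$
and a \emph{non-Wieferich prime} otherwise. The basic result is in \cite[Theorem 2]{Si}.

\begin{theorem}[Silverman, 1988]
Assume the $abc$-conjecture and suppose that $j(E)=0$ or $1728$. Then the number of
non-Wieferich primes $p\le X$ for $P$ is $\gg\sqrt{\log X}$.
\end{theorem}

K\"uhn and M\"uller \cite{KM} removed the condition on $j(E)$, assuming the uniform
$abc$-conjecture for number fields. See Voloch \cite{Vo} and Katz \cite{Ka} for more on the
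problem. As far as we know, there has been no rational point for which the infinitude of the
non-Wieferich primes is proven unconditionally. We supply such points for both of Silverman's
invariants, with a count that is much larger than the conditional one.

\begin{assumption*}
From now on $E,P$ and the integers $d,a,b$ are given by one of the rows of the following table.
$$
\begin{array}{|c|c|c|c|c|c|}
\hline
E & j(E) & P & d & a & b\\ \hline
y^2=x^3+8 & 0 & (2,4) & 6 & 3 & 2\\
y^2=x^3-2x & 1728 & (2,2) & 4 & 2 & 4\\ \hline
\end{array}
$$
\end{assumption*}

In both cases $a=d/2$ and $1/b=1-3/d$, and $E$ has complex multiplication by the $d$-th roots of
unity. The point $2P$ equals $(-7/4,13/8)$, respectively $(9/4,-21/8)$. So $P$ has infinite order
by the Nagell--Lutz theorem.

\begin{theorem}\label{thm:main}
The primes $p\is1\pmod d$ that are non-Wieferich for $P$ have positive lower density in the set
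of all primes. This lower density exceeds $1/24$ for $y^2=x^3+8$ and $1/46$ for $y^2=x^3-2x$.
\end{theorem}

The proof is completed in Section \ref{sec:large}. Here are two consequences.

\begin{corollary}
Theorem \ref{thm:main} holds for every point $P'\in E(\Q)$ of infinite order.
\end{corollary}

\begin{proof}
It is classical that both curves have rank one. Hence $rP'=sP$ with non-zero integers $r,s$. The
kernel of $E(\Z/p^2\Z)\to E(\F_p)$ has order $p$. So $P$ and $P'$ have the same Wieferich primes,
apart from divisors of $rs$.
\end{proof}

\begin{corollary}
Let $D_m^2$ be the denominator of $x(mP)$, so that $D_1,D_2,\ldots$ is an elliptic divisibility
sequence. For a positive proportion of all primes $p$, some $D_m$ is divisible by $p$ and not by $p^2$.
\end{corollary}

\begin{proof}
Take $p$ non-Wieferich and $m=N_p$.
\end{proof}

Our first step is an analogue of \eqref{eisenstein}. Let $p\ge7$. Since $E$ has a rational point
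of order $2$ and $N_p<2p$, the number $N_p$ is prime to $p$. So the $p$-adic logarithm
$\log_EP=N_p^{-1}\log_E(N_pP)$, taken with respect to $\omega=dx/2y$, lies in $p\Z_p$. It lies in
$p^2\Z_p$ precisely when $p$ is a Wieferich prime for $P$.

\begin{theorem}\label{thm:formula}
Let $p=dn+1\ge7$ be a prime. Then
$$
\frac{\log_EP}{p}\is\frac{8^n}{2d}\sum_{j=n+1}^{2n}\frac{1}{j\binom{3n}{j}}\pmod p.
$$
\end{theorem}

For example, both sides are $4$ when $d=6,p=7$, and both are $7$ when $d=4,p=13$. The theorem is
proven in Section \ref{sec:frobenius} by comparing two lifts of Frobenius. One comes from complex
multiplication. The other is $u\mapsto u^p$ on the curve $2v^b=1+u^a$, and it fixes a point above
$P$. Modulo $p^2$ their difference is given by a polynomial whose degree is small enough to
determine it.

Let us sketch the rest of the argument. The sum in Theorem \ref{thm:formula} is governed by
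the recurrence
\begin{equation}\label{rec}
(k+3)g(k)+(k+2d-3)g(k+2d)=1,
\end{equation}
which does not involve $p$. We solve it by an odd function $g$ with $g(1)=0$ on the four classes
$0,d,\pm1$ modulo $2d$. At a Wieferich prime the values on different classes are tied together by
the congruences
\begin{equation}\label{super}
g(k+p)\is g(k)\pmod p,\qquad g(k+p)+g(k-p)\is2g(k)\pmod{p^2},
\end{equation}
for $k$ in a suitable range. From $2N$ values of $g$ we build a non-zero rational number $\Omega$
with $\log|\Omega|\le O(N\log N)$. If nearly all primes $p\is1\pmod d$ were Wieferich, then
\eqref{super} would force $\log|\Omega|\gg N^2$.

\begin{remark}\
\begin{enumerate}
\item The idea of letting one determinant collect high powers of all exceptional primes is due to
Matsusaka \cite{Ma} and Bachmann \cite{Ba}. Nishibuchi \cite{Ni} and Ogarko \cite{Og} derive densities
from it. For the base $2$, the paper \cite{Og} also extracts powers of $2$ by interpolation, sorts
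indices by their squares modulo $p$ and gains divisibility from a reflection. We use all these ideas.
The new ingredients are Theorem \ref{thm:formula}, the congruences \eqref{super} and the choice of $\Omega$.
\item The supersingular primes $p\is-1\pmod d$ contribute only losses. To limit these we use
positive $k\is1\pmod{2d}$ and no positive $k\is-1\pmod{2d}$. As a result, indices with congruent
squares occur for much larger ordinary primes than supersingular ones.
\item The problem for an arbitrary pair $E,P$ remains open. Our proof needs the symmetry
$g(-k)=-g(k)$, which comes from the special position $u=1$ of the point. We have not optimized the
constants.
\end{enumerate}
\end{remark}

\section{Preparations}\label{sec:prep}
Let $\Lambda$ be the set of integers congruent to $0,d,1$ or $-1$ modulo $2d$. The coefficients of
\eqref{rec} do not vanish on $\Lambda$, so on each class a solution is determined by one value.
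If $g(k)$ is a solution, then so is $-g(-k)$. Hence there is a unique odd solution
$g:\Lambda\to\Q$ with $g(1)=0$. Its initial values are
$$
g(0)=g(1)=0,\qquad g(d)=\frac1{2d-6}.
$$

\begin{lemma}\label{lemma:size}
Let $k\in\Lambda$ be positive. Then
\begin{enumerate}
\item[(i)] $|g(k)|\le1$;
\item[(ii)] $\ord_pg(k)\ge-2\log(k+2d)/\log p$ for every odd prime $p$;
\item[(iii)] $2g(k)\in\Z_2$ if $k\is1\pmod{2d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows by induction, since $1+(k+3)\le k+2d-3$. So does (iii), because there
$k+3\is0$ and $k+2d-3\is2\pmod4$.

For (ii) we iterate \eqref{rec}. This writes $g(k)$ as a sum of terms
$$
\pm\frac1q\prod_l\frac{l+3}{l+2d-3},
$$
where $0<q\le k+2d$ and $l$ runs over consecutive members of the class of $k$ below $k$.
If $p\nmid d$, the numbers of multiples of $p^r$ among the numerators and among the denominators
differ by at most one, for each $r$. This gives the bound. If $p=3,d=6$, then either all denominators
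are prime to $3$, or we cancel a factor $3$ in each fraction and argue in the same way.
\end{proof}

On the multiples of $d$ there is a closed formula. We write $(z)_l=z(z+1)\cdots(z+l-1)$ and
$(2l+1)!!=1\cdot3\cdots(2l+1)$.

\begin{lemma}\label{lemma:newton}
For every integer $j$ we have the terminating expansion
$$
g(dj)=\frac{j}{2d}\sum_{l\ge0}\frac{(-1)^l}{(2l+1)!!\,(1/b)_{l+1}}\prod_{i=1}^l(j^2-i^2).
$$
\end{lemma}

\begin{proof}
For $k=d(j-1)$ the recurrence reads
$$
(j-1/b)\,g(d(j-1))+(j+1/b)\,g(d(j+1))=1/d.
$$
Put $\psi_l(j)=j\prod_{i=1}^l(j^2-i^2)$ and $\psi_{-1}(j)=1/j$. From
$\psi_l(j\pm1)=(j\pm l)(j\pm(l+1))\psi_{l-1}(j)$ we get the polynomial identity
$$
(j-1/b)\psi_l(j-1)+(j+1/b)\psi_l(j+1)=2j\psi_l(j)+2(2l+1)(l+1/b)\,j\psi_{l-1}(j).
$$
When we substitute the proposed expansion, the sum telescopes to $1/d$. The expansion is odd in $j$,
so it equals $g(dj)$.
\end{proof}

\begin{lemma}\label{lemma:irrational}
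No rational function of $k$ satisfies \eqref{rec} identically.
\end{lemma}

\begin{proof}
Suppose that a solution has poles in some coset of $2d\Z$. The leftmost of them must be cancelled by
the second coefficient in \eqref{rec}, so it is $3$. The rightmost must be cancelled by the first
coefficient, so it is $-3$. This is absurd. Hence the solution is a non-zero polynomial. But then
the left hand side of \eqref{rec} has positive degree.
\end{proof}

For a finite set $X$ and a function $f$ on it, let $V_f(X)$ be the product of $|f(k)-f(k')|$ over
all unordered pairs of distinct $k,k'\in X$. We shall use the inequality
\begin{equation}\label{split}
2\binom r2+2\binom{m-r}2-\binom m2=\frac{(2r-m)^2-m}{2}\ge-\left\lfloor\frac m2\right\rfloor .
\end{equation}

\begin{lemma}\label{lemma:vandermonde}
Suppose that the values of $f$ on $X$ are $p$-integral rational numbers, and that all their
differences have $\ord_p$ at most $e$. Then for every $I\subset X$,
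$$
2\ord_p\bigl(V_f(I)V_f(X\setminus I)\bigr)\ge\ord_pV_f(X)-e|X|/2.
$$
\end{lemma}

\begin{proof}
The valuation of $V_f$ is the sum over $i=1,\ldots,e$ of the number of pairs whose values are
congruent modulo $p^i$. Apply \eqref{split} to each residue class modulo $p^i$.
\end{proof}

\section{Two Frobenius lifts}\label{sec:frobenius}
In this section $p=dn+1\ge7$ is a prime and $h=3n$. Note that $h+1<p$. Let $\theta=t\frac{d}{dt}$.
For $0\le j\le h$ there is a unique $R_j\in\F_p[t]$ of degree $\le h$ such that
$$
(\theta-j)R_j=(1+t)^h-\binom hjt^j,\qquad R_j(-1)=0.
$$
Indeed, the first condition fixes all coefficients except that of $t^j$.

\begin{lemma}\label{lemma:R}
We have $t^hR_j(1/t)=-R_{h-j}(t)$ and, for $1\le j\le h$,
$$
(h+1-j)\,tR_{j-1}(t)-jR_j(t)=(1+t)^{h+1}.
$$
\end{lemma}

\begin{proof}
The polynomial $-t^hR_j(1/t)$ satisfies the conditions that define $R_{h-j}$. For the second identity
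apply $\theta-j$ and use $(h+1-j)\binom h{j-1}=j\binom hj$. Both sides give $((h+1-j)t-j)(1+t)^h$.
So their difference is a constant times $t^j$, and it vanishes at $t=-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formula}]
Let $C$ be the smooth projective model over $\Z_p$ of the genus one curve $2v^b=1+u^a$, and put
$t=u^a$. Define $\rho:C\to E$ by $\rho(u,v)=(2u,4v)$ if $d=6$ and by $\rho(u,v)=(2v^2,2uv)$ if $d=4$.
In both cases
$$
\rho(1,1)=P,\qquad\rho^*\omega=\frac{du}{4v^{b-1}}.
$$
The $d$-th roots of unity lie in $\Z_p$. If $\zeta^a=\xi^b=1$, then $\rho$ carries
$(u,v)\mapsto(\zeta u,\xi v)$ to the automorphism of $E$ which multiplies $\omega$ by $\zeta\xi$.

The reduction of $E$ is ordinary, and its Frobenius lifts to an endomorphism $\pi$ of $E$ over $\Z_p$.
We also write $\pi\in p\Z_p$ for its eigenvalue on $\omega$. The second lift lives on the affine curve
$U=C\setminus\{v=0\}$, modulo $p^2$. It is given by
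$$
\phi(u)=u^p,\qquad\phi(v)=v^p\eta,\qquad
\eta=\left(\frac{2^{p-1}(1+t^p)}{(1+t)^p}\right)^{1/b}\is1\pmod p .
$$
The function $\eta$ is a unit on $U$, and the coordinate ring of $U$ is spanned by the monomials
$u^iv^{-j}$ with $0\le i/a\le j/b$. So $\phi$ maps $U$ to itself. It fixes the point $(1,1)$.

The map $\rho\phi-\pi\rho$ from $U$ to $E$ is zero modulo $p$. Its composition with the local parameter
$-x/y$ at $O$ therefore has the form $pf$, where $f$ is a regular function on $U$ modulo $p$.
At $(1,1)$ this map takes the value $P-\pi P$, hence
\begin{equation}\label{value}
f(1,1)\is\frac{(1-\pi)\log_EP}{p}\is\frac{\log_EP}{p}\pmod p.
\end{equation}
By pulling back $\omega$ we get $p\,df\is\phi^*\rho^*\omega-\pi\rho^*\omega\pmod{p^2}$.
Put $H=4v^{(b-1)p}f$. Since $(b-1)(p-1)=bh$, we find
\begin{equation}\label{dH}
dH=\bigl(t^{2n}-\gamma(1+t)^h\bigr)\,du
\end{equation}
for some $\gamma\in\F_p$.

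Next we look at the points with $v=0$. There $v$ is an \'etale coordinate, so $v\mapsto v^p$ defines
a local Frobenius lift without poles. Comparison with this lift shows that $f$ differs from
$$
\frac{\phi(v)-v^p}{p}\left(\frac{\rho^*\omega}{dv}\right)^p
$$
by a function that is regular at these points. Now
$\phi(v)^b=(1+(2v^b-1)^p)/2$ lies in $v^{bp}+pv^b\Z_p[v]$. Hence $(\phi(v)-v^p)/p$ has a pole of order at most
$(b-1)p-b$. We conclude that $H$ is regular on the affine curve $2v^b=1+u^a$ and vanishes where $v=0$.

Both lifts commute with the automorphisms above. So $(u,v)\mapsto(\zeta u,\xi v)$ multiplies $f$ by
$\zeta\xi$ and $H$ by $\zeta$. It follows that $H=uR(t)$ with $R\in\F_p[t]$ and $R(-1)=0$. Since $f$ is
regular at infinity we have $1+a\deg R\le a(b-1)p/b=3p/2$, that is, $\deg R\le h$.

As $2an\is-1\pmod p$, equation \eqref{dH} says that $a(\theta-2n)R=t^{2n}-\gamma(1+t)^h$. The coefficient
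of $t^{2n}$ gives $\gamma\binom h{n}=1$, and so $R=-\gamma R_{2n}/a$. Together with \eqref{value} this yields
\begin{equation}\label{logR}
\frac{\log_EP}{p}\is-\frac{R_{2n}(1)}{2d\binom hn}\pmod p.
\end{equation}
Finally, Lemma \ref{lemma:R} gives $R_n(1)=-R_{2n}(1)$ and
$$
\frac{R_{j-1}(1)}{\binom h{j-1}}-\frac{R_j(1)}{\binom hj}=\frac{2^{h+1}}{j\binom hj}.
$$
Sum this over $n<j\le2n$ and substitute the result in \eqref{logR}.
\end{proof}

The comparison of two Frobenius lifts modulo $p^2$ is a standard device, see \cite{DI}. For its
relation with $p$-adic logarithms on abelian varieties see \cite{Bu}.

\begin{proposition}\label{prop:super}
Suppose that $p=dn+1\ge7$ is a Wieferich prime for $P$. Let $k\is p-1\pmod{2d}$ and $|k|\le3(p-1)$.
Then $g(k)$ and $g(k\pm p)$ are $p$-integral and satisfy \eqref{super}.
\end{proposition}

\begin{proof}
The integers in question are $k_j=3(p-1)-2dj$ with $0\le j\le h$. They form a set $K$ which is
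symmetric about $0$. Denote the left hand side of \eqref{rec} by $Lg(k)$. For $1\le j\le h$ its
coefficients at $k_j$ are
$$
k_j+3\is-2dj,\qquad k_j+2d-3\is2d(h+1-j)\pmod p,
$$
and these are $p$-adic units. Since $K$ contains $0$ or $d$, we see that $g$ is $p$-integral on $K$.
We also see that a $p$-integral solution of $Ly\is0\pmod{p^r}$ on $K$ is zero modulo $p^r$ as soon as it
is zero at one point. This applies to every odd solution, because then $y(0)\is0$ or $(2d-6)y(d)\is0$.

By Lemma \ref{lemma:R} the function $k_j\mapsto R_j(1)/(2^{h+2}d)$ is an odd solution of \eqref{rec}
modulo $p$. So it equals $g$ modulo $p$. Since $k_{2n}=1-p$, our hypothesis and \eqref{logR} give
$g(1-p)\is0\pmod p$.

Put $g_\pm(k)=g(k\pm p)$ for $k\in K$. Then $g_+(1-p)=g(1)=0$, so $g_+$ is $p$-integral on $K$.
So is $g_-(k)=-g_+(-k)$. Moreover,
$$
Lg_\pm(k)=1\mp p\bigl(g_\pm(k)+g_\pm(k+2d)\bigr).
$$
Thus $g_+-g$ solves $Ly\is0\pmod p$ and vanishes modulo $p$ at $1-p$. Hence $g_+\is g$, and by
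symmetry $g_-\is g\pmod p$. Now add the two displayed equations. We find that $g_++g_--2g$ solves
$Ly\is0\pmod{p^2}$. It is odd, so it vanishes modulo $p^2$.
\end{proof}

\section{The determinant}\label{sec:det}
Let $N$ be a large integer. All implied constants below are absolute. Put
$$
A=\{1+2di:\ 0\le i\le N\},\qquad B=\{dj:\ 1\le j\le N\}.
$$
Let $G(k)=g(k)/k$ and consider the row vector
$$
\mathbf r(k)=\bigl(1,k^2,\ldots,k^{2N-2},\,G(k),k^2G(k),\ldots,k^{2N-2}G(k)\bigr),
$$
which is an even function of $k$.

\begin{lemma}
The $2N+1$ vectors $\mathbf r(k)$ with $k\in A\cup B$ span $\Q^{2N}$.
\end{lemma}

\begin{proof}
Otherwise there are an odd polynomial $S$ of degree $\le2N-1$ and an even polynomial $W$ of degree
$\le2N-2$, not both zero, such that $S(k)=W(k)g(k)$ on $A\cup B$. By symmetry this also holds on
$-A$, on $-B$ and at $0$. Clearly $W\ne0$. The polynomial
$$
(k+3)S(k)W(k+2d)+(k+2d-3)S(k+2d)W(k)-W(k)W(k+2d)
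$$
has degree $\le4N-2$. By \eqref{rec} it vanishes at $N$ points of $A$, at $N$ points of $-A$ and at the
$2N-1$ points $dj$ with $-N\le j\le N-2$. So it is zero. Then $S/W$ contradicts Lemma \ref{lemma:irrational}.
\end{proof}

We delete one element from $A\cup B$ in such a way that the remaining set $X$ satisfies
$\Delta:=\det(\mathbf r(k))_{k\in X}\ne0$. We write $V$ for $V_f$ with $f(k)=k^2$ and define
$$
\Omega=\Delta^2/V(X).
$$
Consider a minor with set of rows $Y\subset X$ which uses $r$ of the last $N$ columns. By Laplace expansion
it is an integer linear combination of the products
\begin{equation}\label{laplace}
V(I)V(Y\setminus I)\prod_{k\in I}G(k),\qquad I\subset Y,\quad |I|=r.
\end{equation}
For $\Delta$ itself the coefficients are $\pm1$.

\begin{lemma}\label{lemma:small}
We have $0<\Omega\le16^NN!$. For every odd prime $p$ we have $\ord_p\Omega\ge-O(N\log N/\log p)$.
\end{lemma}

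\begin{proof}
When $|I|=N$, the quotient $V(I)^2V(X\setminus I)^2/V(X)$ is the absolute value of the Cauchy determinant
$\det(1/(k^2-l^2))_{k\in I,\,l\in X\setminus I}$. So it is at most $N!$. There are at most $4^N$ sets $I$,
and $|G|\le1$. This proves the first statement. The second follows from \eqref{laplace},
Lemma \ref{lemma:size}(ii) and Lemma \ref{lemma:vandermonde}.
\end{proof}

\begin{proposition}\label{prop:two}
Let $w=\ord_2b$. Then $\ord_2\Omega\ge(1+w/2)N^2-O(N\log N)$.
\end{proposition}

\begin{proof}
Replace $k^2$ by $\tau=bk^2/d^2$ and $G$ by $2d^2G$ in the definition of $\Omega$. This changes
$\ord_2\Omega$ by $O(N)$. Put $A'=A\cap X$, $B'=B\cap X$ and $q=|A'|$, and expand $\Delta$ along the rows in $B'$.

On $B$ we have $\tau=bj^2$. By Lemma \ref{lemma:newton},
$$
2d^2G=\sum_{l<N}\frac{(-1)^l\,b}{(2l+1)!!}\prod_{i=1}^l\frac{\tau-bi^2}{1+bi}
$$
there. This is a polynomial in $\Z_2[\tau]$. So every minor with rows $B'$ is divisible by $V_\tau(B')$ in $\Z_2$.

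On $A$ we have $\ord_2\tau=-w$, and $2d^2G\in\Z_2$ by Lemma \ref{lemma:size}(iii). Divide each of these rows
by $\tau^{N-1}$, and apply \eqref{laplace} and Lemma \ref{lemma:vandermonde} with the variable $1/\tau$.
Every minor $M$ with rows $A'$ then satisfies
$$
2\ord_2M\ge\ord_2V_{1/\tau}(A')-2wq(N-1)-O(N\log N).
$$
Furthermore,
\begin{align*}
\ord_2V_{1/\tau}(A')&=\ord_2V_\tau(A')+wq(q-1),\\
\ord_2V_\tau(X)&=\ord_2V_\tau(A')+\ord_2V_\tau(B')-wq(2N-q).
\end{align*}
The terms with $w$ add up to $wq\ge0$, and we are left with
$\ord_2\Omega\ge\ord_2V_\tau(B')-O(N\log N)$. Finally, each of the sums $\sum\ord_2(j-i)$ and
$\sum\ord_2(j+i)$ over $1\le i<j\le N$ equals $N^2/2+O(N\log N)$. Hence
$\ord_2V_\tau(B')=(1+w/2)N^2+O(N\log N)$.
\end{proof}

\section{Large primes}\label{sec:large}
In this section $p$ is a prime with $p^2>5dN$. Let $\epsilon=\pm1$ be such that $p\is\epsilon\pmod d$ and put
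$$
\lambda=2dN/p.
$$
We sort the elements of $A\cup B$ by their squares modulo $p$.

Let $\cC$ be the class of $1-\epsilon p$ modulo $2d$. It is $2d\Z$ or $d+2d\Z$. For an integer $k$ choose
$\hat k\in\cC$ with $\hat k\is k\pmod p$; it is unique modulo $2dp$. Denote by $\|z\|$ the distance from $z$ to
$2d\Z$. We call $\|\hat k/p\|\in[0,d]$ the \emph{position} of $k$. Two integers have the same position
precisely when their squares are congruent modulo $p$. Consecutive positions are $2d/p$ apart. Define the
\emph{polar zone} by
$$
Z=[0,3)\ \text{ if }\epsilon=1,\qquad Z=(3,d]\ \text{ if }\epsilon=-1.
$$

\begin{lemma}\label{lemma:poles}
Let $k\in A\cup B$. Then $\ord_pg(k)\ge-1$. If equality holds, then the position of $k$ lies in $Z$, and
some $l\is k\pmod{2d}$ with $0\le l<k$ has its position outside $Z$.
\end{lemma}

\begin{proof}
The numbers $\pm(3\epsilon p-3)$ lie in $\cC$. So $p$ divides $l+3$ precisely when $\hat l/p$ passes
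$3\epsilon$ modulo $2d$ in the step from $l$ to $l+2d$. These are the steps that leave $Z$. In the same way,
$p$ divides $l+2d-3$ precisely in the steps that enter $Z$. Neither coefficient is divisible by $p^2$.
The initial values of $g$ are $p$-integral. By \eqref{rec} a simple pole can arise on entering $Z$, and it
disappears on leaving $Z$.
\end{proof}

We can take $\hat k=k-\epsilon p$ for $k\in A$, and $\hat k=k$ or $k+dp$ for $k\in B$. Thus the positions
of the elements of $A$ and of the two classes in $B$ move in steps $2d/p$ along the three paths
$$
\alpha(t)=\|t-\epsilon\|\quad(0\le t\le\lambda),\qquad
\beta_0(t)=\|t\|,\quad\beta_1(t)=\|d+t\|\quad(0\le t\le\lambda/2),
$$
up to a time shift of $1/p$ for $\alpha$. These paths have unit speed and are reflected at $0$ and $d$.
The path $\alpha$ starts at $1$. It goes down first if $\epsilon=1$ and up first if $\epsilon=-1$.

For $s\in(0,d)$ let $m(s)$ be the total number of passages of the paths through $s$. Call a passage
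\emph{polar} if $s\in Z$ and the path has been outside $Z$ before. Let $\mu(s)$ be the number of polar
passages. Call $s$ \emph{clean} if $\epsilon=1$, $s\in Z$, $m(s)\ge2$ and $\mu(s)=0$. Define the \emph{cost}
and the \emph{gain} at $s$ by
$$
c(s)=\left\lfloor\frac{m(s)}2\right\rfloor+2\min\left(\mu(s),\left\lceil\frac{m(s)}2\right\rceil\right),
\qquad
e(s)=\begin{cases}2(m(s)-1)&\text{if $s$ is clean,}\\0&\text{otherwise,}\end{cases}
$$
and put
$$
\Phi_\epsilon(\lambda)=\int_0^d\bigl(e(s)-c(s)\bigr)\,ds.
$$
Let $\mathcal N$ be the set of primes $p\is1\pmod d$ that are non-Wieferich for $P$.

\begin{proposition}\label{prop:large}
Put $\chi(p)=1$ if $p\in\mathcal N$ and $p\le3dN$, and $\chi(p)=0$ otherwise. Then
$$
\ord_p\Omega\ge N\,\frac{\Phi_\epsilon(\lambda)}{\lambda}-2N\chi(p)-O(1+\lambda).
$$
If $p>5dN$, then $\ord_p\Omega\ge0$.
\end{proposition}

\begin{proof}
If $p>5dN$, all entries of $\Delta$ are $p$-integral and $V(X)$ is a unit. In general we partition $X$ into
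blocks $Y$ according to position. Each has $O(1+\lambda)$ elements. Let $\nu(Y)$ be the minimum of
$2\ord_pM-\ord_pV(Y)$ over the minors $M$ with rows $Y$. By Laplace expansion,
$\ord_p\Omega\ge\sum_Y\nu(Y)$.

Let $Y$ be a block of $m$ elements prime to $p$, and suppose that $g$ has a pole at no more than $\mu$ of them.
All differences $k^2-l^2$ within $Y$ have valuation $1$. By \eqref{laplace} and \eqref{split},
$$
\nu(Y)\ge\min_r\left(\frac{(2r-m)^2-m}{2}-2\min(r,\mu)\right).
$$
The expression in brackets is at least $-\lfloor m/2\rfloor-2\mu$. It is also at least
$((2r-m-1)^2-1-3m)/2\ge-\lfloor m/2\rfloor-2\lceil m/2\rceil$. For the block of multiples of $p$ the
differences have valuation $2$ and $\ord_pG\ge-2$, so the same argument gives $\nu(Y)\ge-5m$.

Thus every block has $\nu(Y)\ge-O(1+\lambda)$. We use this bound for the multiples of $p$, for the position
of the deleted element, and for the $O(1)$ positions within one step of $0$, $d$ or an end point of a path.
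At any other position $s$ the block has $m(s)$ elements, and by Lemma \ref{lemma:poles} at most $\mu(s)$
of them are poles. Hence $\nu(Y)\ge-c(s)$.

Suppose in addition that $s$ is clean and that $p$ is a Wieferich prime. Put $k=ps$. Then
$k\is p-1\pmod{2d}$ and $0<k\le3(p-1)$. Only $\beta_0$ with $t<3$ and $\alpha$ with $t<4$ pass through $s$.
So $Y\subset\{k,\,p+k,\,p-k\}$. By Proposition \ref{prop:super} there is a $p$-integral vector $\mathbf r'$
such that
$$
\mathbf r(p\pm k)=\mathbf r(k\pm p)\is\mathbf r(k)\pm p\,\mathbf r'\pmod{p^2}.
$$
If $m(s)=2$, all minors with rows $Y$ are therefore divisible by $p$, and $\nu(Y)\ge1$. If $m(s)=3$, they are
divisible by $p^3$, and $\nu(Y)\ge3$. In both cases $\nu(Y)\ge e(s)-c(s)$.

We now sum over the positions, whose spacing is $\lambda/N$. The step functions $c$ and $e$ have $O(1)$ jumps
and size $O(1+\lambda)$. So we obtain the proposition when $p\notin\mathcal N$. When $p\in\mathcal N$ we must
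subtract $(N/\lambda)\int e$. At a clean point $m(s)-1$ is at most the number of passages of $\alpha$,
hence $\int e\le2\lambda$. If $p>3dN$, then $\lambda<2/3$ and there are no clean points.
\end{proof}

What remains is an elementary computation with the three paths. It is carried out in Appendices A and B,
with the following result.

\begin{lemma}\label{lemma:integral}
There are functions $\varphi_\epsilon\le\Phi_\epsilon$ on $(0,\infty)$, each consisting of finitely many linear
pieces and zero on $(0,2/3)$, such that
$$
J:=\int_0^\infty\bigl(\varphi_1(\lambda)+\varphi_{-1}(\lambda)\bigr)\frac{d\lambda}{\lambda^3}
$$
satisfies $J>0.0837$ if $d=6$ and $J=-97/450$ if $d=4$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We estimate $\log\Omega=\sum_p\ord_p\Omega\cdot\log p$ from below. For $p=2$ we use Proposition \ref{prop:two}.
By Lemma \ref{lemma:small} the odd primes $p\le\sqrt{5dN}$ contribute at least $-O(N^{3/2}\log N)$.
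For the other primes we use Proposition \ref{prop:large}, whose error terms add up to $O(N\log N)$.

The quotient $\varphi_\epsilon(\lambda)/\lambda$ is a bounded, piecewise continuous function of $p/N$ which vanishes
for $p/N>3d$. So the prime number theorem for the two classes modulo $d$ gives
$$
\sum_{\substack{p\is\epsilon\ (\mathrm{mod}\ d)\\ p^2>5dN}}N\,\frac{\varphi_\epsilon(\lambda)}{\lambda}\log p
=d\,N^2\int_0^\infty\varphi_\epsilon(\lambda)\frac{d\lambda}{\lambda^3}+o(N^2).
$$
Put $\delta=(1+w/2)\log2+d\cdot J$. Since $\log\Omega\le O(N\log N)$ by Lemma \ref{lemma:small}, we arrive at
$$
2N\sum_{p\in\mathcal N,\ p\le3dN}\log p\ge(\delta-o(1))N^2 .
$$
This holds for all large $N$. Hence $\mathcal N$ has lower density at least $\delta/(6d)$ among the primes.

If $d=6$, then $\delta>\frac32\log2+0.502>1.54$, and $\delta/36>1/24$. If $d=4$, then
$\delta=2\log2-194/225>0.524$, and $\delta/24>1/46$.
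\end{proof}

\section{Appendix A: ordinary primes}
In both appendices we use the following values of the cost.
$$
\begin{array}{|c|c|c|c|c|}
\hline
 & m=1 & m=2 & m=3 & m=4\\ \hline
\mu=0 & 0 & 1 & 1 & 2\\
\mu=1 & 2 & 3 & 3 & 4\\
\mu\ge2 &  & 3 & 5 & 6\\ \hline
\end{array}
$$
At a clean point $e-c$ equals $1$ if $m=2$ and $3$ if $m=3$. For large $\lambda$ we use that $c\le m/2$
outside $Z$ and $c\le(3m+1)/2$ in $Z$. Since $\int m=2\lambda$, this gives
\begin{equation}\label{crude}
\Phi_\epsilon(\lambda)\ge-\lambda-T-|Z|/2,
\end{equation}
where $T$ is the total time that the three paths spend in $Z$ and $|Z|$ is the length of $Z$.

In this appendix $\epsilon=1$, so $Z=[0,3)$. For $\lambda\le2$ there are no polar passages and the two cases
behave alike. If $\lambda\le2/3$, the paths are disjoint and $\Phi_1=0$. If $2/3\le\lambda\le1$, the interval
$(1-\lambda,\lambda/2)$ is clean with $m=2$. If $1\le\lambda\le2$, the interval $(0,\lambda-1)$ is clean with
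$m=3$ and $(\lambda-1,\lambda/2)$ is clean with $m=2$.

For $2\le\lambda\le2d-2$ the interval $(0,1)$ is clean with $m=3$, and $(1,\min(\lambda/2,d-\lambda/2))$ is
clean with $m=2$. So the clean points contribute $2+\min(\lambda/2,d-\lambda/2)$ to $\Phi_1$. Below we give the
total cost of the other points. In the tables, the last row is the integral of
$\varphi_\epsilon(\lambda)\lambda^{-3}$ over the interval in the first row.

\subsection{The case $d=6$}
\begin{itemize}
\item[--] $2\le\lambda\le14/3$. There is no further cost.
\item[--] $14/3\le\lambda\le6$. The paths $\alpha,\beta_1$ overlap on $(6-\lambda/2,\lambda-1)$, outside $Z$.
The cost is $3\lambda/2-7$.
\item[--] $6\le\lambda\le10$. On $(6-\lambda/2,3)$ we have $m=3,\mu=1$, which costs $3(\lambda/2-3)$. The
interval $(3,6)$ costs $\lambda-4$ if $\lambda\le7$, and $3+\max(0,3\lambda/2-13)\le\lambda-4$ if $\lambda\ge7$.
\item[--] $\lambda\ge10$. The path $\alpha$ is in $Z$ for $t\in(0,4),(10,16),\ldots$, in total at most
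$\lambda/2+2$. At almost every time exactly one of $\beta_0,\beta_1$ is in $Z$. Use \eqref{crude} with $T\le\lambda+2$.
\end{itemize}
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{|c|c|c|c|c|c|c|}
\hline
\lambda & [\frac23,1] & [1,2] & [2,\frac{14}3] & [\frac{14}3,6] & [6,10] & (10,\infty)\\ \hline
\varphi_1 & \frac32\lambda-1 & \frac52\lambda-2 & \frac12\lambda+2 & 9-\lambda & 21-3\lambda & -2\lambda-\frac72\\ \hline
\int & \frac18 & \frac12 & \frac{17}{49} & \frac5{147} & -\frac1{75} & -\frac{87}{400}\\ \hline
\end{array}
$$
The sum of the last row is $0.77511\ldots$

\subsection{The case $d=4$}
\begin{itemize}
\item[--] $2\le\lambda\le10/3$. On $(4-\lambda/2,3)$ we have $m=\mu=1$. The cost is $\lambda-2$.
\item[--] $10/3\le\lambda\le4$. In addition $\alpha,\beta_1$ overlap on $(4-\lambda/2,\lambda-1)$. This adds
$3\lambda/2-5$.
\item[--] $4\le\lambda\le6$. On $(4-\lambda/2,3)$ we have $m\le3,\mu=1$, which costs $3(\lambda/2-1)$. The
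interval $(3,4)$ costs $\min(\lambda-4,1)\le\lambda-4$.
\item[--] $6\le\lambda\le10$. The polar parts of $\alpha,\beta_0,\beta_1$ have lengths $\lambda-6$, $0$,
$\lambda/2-1$. Since $c\le m/2+2\mu$, the cost of all points together is at most $4\lambda-14$.
\item[--] $\lambda\ge10$. The path $\alpha$ is in $Z$ for $t\in(0,4),(6,12),\ldots$, in total at most
$3\lambda/4+1$. For $\beta_0$ the times are $(0,3),(5,11),\ldots$ and for $\beta_1$ they are $(1,7),(9,15),\ldots$,
together at most $3\lambda/4+1/2$. Use \eqref{crude}.
\end{itemize}
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{|c|c|c|c|c|c|c|c|}
\hline
\lambda & [\frac23,1] & [1,2] & [2,\frac{10}3] & [\frac{10}3,4] & [4,6] & (6,10] & (10,\infty)\\ \hline
\varphi_1 & \frac32\lambda-1 & \frac52\lambda-2 & 4-\frac12\lambda & 9-2\lambda & 13-3\lambda & 14-4\lambda & -\frac52\lambda-3\\ \hline
\int & \frac18 & \frac12 & \frac{11}{50} & \frac{19}{800} & -\frac7{288} & -\frac{32}{225} & -\frac{53}{200}\\ \hline
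\end{array}
$$
The sum of the last row is $787/1800$.

\section{Appendix B: supersingular primes}
Here $\epsilon=-1$, so $Z=(3,d]$ and there are no clean points. For $\lambda\le2$ the paths are disjoint and
have no polar passages, so $\Phi_{-1}=0$.

\subsection{The case $d=6$}
\begin{itemize}
\item[--] $2\le\lambda\le10/3$. The paths $\alpha,\beta_0$ overlap on $(1,\lambda/2)$, and $\alpha$ is polar on
$(3,1+\lambda)$. The cost is $(\lambda/2-1)+2(\lambda-2)$.
\item[--] $10/3\le\lambda\le5$. In addition $\alpha,\beta_1$ overlap on $(6-\lambda/2,1+\lambda)$. This adds
$3\lambda/2-5$.
\item[--] $5\le\lambda\le6$. Now $\alpha$ returns over $(11-\lambda,6)$. The cost is $\lambda/2-1$ outside $Z$
and $6+\lambda/2+2(\lambda-5)$ in $Z$.
\item[--] $6\le\lambda\le8$. The cost outside $Z$ is $2$. The path $\beta_1$ and the first passage of $\alpha$
cover $Z$ and cost $9$. The path $\beta_0$ on $(3,\lambda/2)$ and the return of $\alpha$ add at most
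$2(\lambda/2-3)+2(\lambda-5)$.
\item[--] $\lambda\ge8$. The path $\alpha$ is in $Z$ for $t\in(2,8),(14,20),\ldots$, in total at most
$\lambda/2+2$. Again $T\le\lambda+2$ in \eqref{crude}.
\end{itemize}
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{|c|c|c|c|c|}
\hline
\lambda & [2,\frac{10}3] & [\frac{10}3,5] & [5,8] & (8,\infty)\\ \hline
\varphi_{-1} & 5-\frac52\lambda & 10-4\lambda & 5-3\lambda & -2\lambda-\frac72\\ \hline
\int & -\frac1{10} & -\frac3{20} & -\frac{21}{128} & -\frac{71}{256}\\ \hline
\end{array}
$$
The sum of the last row is $-0.69140625$. Together with Appendix A this gives $J>0.0837$.

\subsection{The case $d=4$}
\begin{itemize}
\item[--] $2\le\lambda\le3$. The path $\alpha$ overlaps $\beta_0$ on $(1,\lambda/2)$ and $\beta_1$ on
$(4-\lambda/2,1+\lambda)$, and it is polar on $(3,1+\lambda)$. The cost is
$(\lambda/2-1)+(3\lambda/2-3)+2(\lambda-2)$.
\item[--] $3\le\lambda\le4$. Now $\alpha$ returns over $(7-\lambda,4)$. The cost is $\lambda-2$ outside $Z$ and
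$3+2(\lambda-3)$ in $Z$.
\item[--] $4\le\lambda\le6$. The zone $Z$ costs $5$ and $(0,1)$ costs nothing. On $(1,3)$ we have $m\le3$,
except that $m=4$ when $7-\lambda<s<\lambda/2$. The total is $7+\max(0,3\lambda/2-7)\le\lambda+3$.
\item[--] $\lambda\ge6$. The path $\alpha$ is in $Z$ for $t\in(2,4),(10,12),\ldots$, in total at most
$\lambda/4+1$. For $\beta_0$ the times are $(3,5),(11,13),\ldots$ and for $\beta_1$ they are $(0,1),(7,9),\ldots$,
together at most $\lambda/4+1/2$. Use \eqref{crude}.
\end{itemize}
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{|c|c|c|c|c|}
\hline
\lambda & [2,3] & [3,4] & [4,6] & (6,\infty)\\ \hline
\varphi_{-1} & 8-4\lambda & 5-3\lambda & -\lambda-3 & -\frac32\lambda-2\\ \hline
\int & -\frac19 & -\frac{37}{288} & -\frac{13}{96} & -\frac5{18}\\ \hline
\end{array}
$$
The sum of the last row is $-47/72$. Hence $J=787/1800-47/72=-97/450$, which completes the proof of
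Lemma \ref{lemma:integral}.

\begin{thebibliography}{99}

\bibitem{Ba} H. Bachmann, \emph{There are infinitely many non-Wolstenholme and non-Wieferich primes},
arXiv:2612.09531 (2026).

\bibitem{Bu} A. Buium, \emph{Differential characters of abelian varieties over $p$-adic fields},
Invent. Math. 122 (1995), 309--340.

\bibitem{DI} P. Deligne, L. Illusie, \emph{Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham},
Invent. Math. 89 (1987), 247--270.

\bibitem{Ka} N. M. Katz, \emph{Wieferich past and future}, in: Topics in finite fields,
Contemp. Math. 632 (2015), 253--270.

\bibitem{KM} U. K\"uhn, J. S. M\"uller, \emph{A height inequality for rational points on elliptic curves
implied by the $abc$-conjecture}, arXiv:1210.6543.

\bibitem{Ma} T. Matsusaka, \emph{One of the numbers $Z_{\mathcal A}(3)$ and $Z_{\mathcal A}(5)$ is non-zero},
arXiv:2611.36287 (2026).

\bibitem{Ni} Y. Nishibuchi, \emph{Infinitude of non-Wall-Sun-Sun primes: at least $4.07\%$ of primes are
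non-Wall-Sun-Sun primes}, arXiv:2612.24870 (2026).

\bibitem{Og} V. Ogarko, \emph{More than one third of primes are non-Wieferich}, arXiv:2612.36233 (2026).

\bibitem{Si} J. H. Silverman, \emph{Wieferich's criterion and the $abc$-conjecture},
J. Number Theory 30 (1988), 226--237.

\bibitem{Vo} J. F. Voloch, \emph{Elliptic Wieferich primes}, J. Number Theory 81 (2000), 205--209.

\end{thebibliography}

\end{document}
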